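\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\zi}{\zeta^{\mathrm{int}}}
\newcommand{\ze}{\zeta^{\mathrm{ext}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Sharp decay and scattering near the Gross--Pitaevskii vortex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider small, localized, equivariant perturbations of the degree-one vortex of the Gross--Pitaevskii equation in the plane. We prove that they decay uniformly in space at the rate $t^{-2/3}$, that this rate is optimal, and that they scatter in the energy norm to solutions of the linearized equation. The nonlinearity is quadratic and not localized, and the linearized operator has no spectral gap.

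The proof carries over to this setting the method introduced by Germain and Pusateri for one dimensional Klein--Gordon equations. We write the quadratic interactions in distorted Fourier space, apply a normal form to the singular part of their spectral distribution only, and measure the profile in a weighted norm which degenerates at the resonant frequency.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper describes the radiation emitted by a slightly perturbed quantized vortex. We determine how fast the perturbation decays on the whole plane, and what it looks like for large times.

\subsection{The model and motivation}

\subsubsection{The equation}
The Gross--Pitaevskii equation
\begin{equation}\tag{GP}\label{GP}
i\partial_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad (t,x)\in\R\times\R^2,
\end{equation}
has the stationary solution $V=\rho(r)e^{i\theta}$, called the vortex of degree one. Its profile is smooth and satisfies (\cite{HH}; see \cite[Lemma 3.1]{CGP})
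\begin{equation}\label{rho}
\rho(0)=0,\qquad \rho'>0\ \text{ on }[0,\infty),\qquad |\partial_r^j(1-\rho^2)|\lesssim_j\jb r^{-2-j}.
\end{equation}
The flow preserves equivariant functions $\psi=(\rho(r)+u(t,r))e^{i\theta}$. Let
\[
u=\alpha+i\beta,\qquad n=2\rho\alpha+|u|^2,\qquad
L=-\partial_r^2-\tfrac1r\partial_r+\tfrac1{r^2}+\rho^2-1,\qquad L_+=L+2\rho^2 .
\]
Then \eqref{GP} reads
\begin{equation}\label{sys}
\partial_t\alpha=L\beta+n\beta,\qquad \partial_t\beta=-L_+\alpha-\rho|u|^2-n\alpha .
\end{equation}
Its linearization is
\begin{equation}\label{lin}
\partial_t\alpha=L\beta,\qquad \partial_t\beta=-L_+\alpha ,
\end{equation}
with dispersion relation $\om(k)=k\sqrt{k^2+2}$ at spatial infinity.

\subsubsection{Motivation}
The long-time behavior of solutions near $V$ is a long-standing question \cite{WX,GPS}. The linear theories of \cite{CGP,LSS} were built as a first step toward its equivariant version. Three features put it beyond the reach of dispersive estimates alone.
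\begin{itemize}
\item The quadratic terms have coefficients which do not decay in space, and the linear decay rate $t^{-2/3}$ is not integrable.
\item There is no spectral gap. Phase invariance produces the resonance $L\rho=0$, and the $L^2$ norm of a generic solution of \eqref{lin} is unbounded.
\item Since $\om$ is convex, there are exact three-wave resonances. Since it is almost linear near $0$, long waves travelling together are almost resonant.
\end{itemize}

\subsection{Previous results}

\subsubsection{The vortex}
Linear and variational stability were studied in \cite{Mir,WX,dPFK}. B\'ethuel and Smets \cite{BS} proved global well-posedness in $V+H^1$. Gravejat, Pacherie and Smets \cite{GPS} proved orbital stability, without symmetry.

The work closest to ours is that of Collot, Germain and Pacherie \cite{CGP}. They constructed the distorted Fourier transform for \eqref{lin} and proved that localized solutions of \eqref{lin} decay like $t^{-2/3}$. They also announced a sequel on the nonlinear problem, which to our knowledge has not appeared. L\"uhrmann, Schlag and Shahshahani \cite{LSS} independently constructed the transform at small energies. For relativistic vortices we mention the linear estimates of \cite{PP}, and the asymptotic stability theorem of \cite{LPPSS} for the abelian Yang--Mills--Higgs model, where the radiation is massive.

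\subsubsection{The constant state}
Gustafson, Nakanishi and Tsai proved scattering near $\psi=1$ in dimensions at least three \cite{GNT1,GNT3}; see also \cite{GHN}. In two dimensions they constructed solutions with prescribed asymptotics \cite{GNT2}. The change of unknown in Section \ref{secdec} is a variable coefficient version of theirs.

\subsubsection{The distorted Fourier transform in nonlinear problems}
Germain and Pusateri \cite{GP} treated quadratic Klein--Gordon equations with a potential on the line, by combining the distorted Fourier transform with the analysis of space-time resonances \cite{GMS}. We take from \cite{GP} the splitting of the quadratic spectral distribution into a singular and a regular part, the normal form restricted to the singular part, and the use of a degenerate weighted norm.

Other borrowed tools are the dyadic localization of profiles in space and frequency \cite{IP}, the smoothing and Strichartz estimates of \cite{KPV}, and the implementation of normal forms by a decomposition in modulation, as in \cite{HHK}.

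\subsection{Main result}
The energy norm associated with \eqref{lin} is, for our purposes,
\[
\|u\|_{\cE}=\big\|\,|\Re u|+|\partial_ru|+|u|/r\,\big\|_{L^2(r\,dr)} .
\]

\begin{thm}\label{main}
There are $\e_*,c,C>0$ with the following property. Let $\psi_0=(\rho+u_0)e^{i\theta}$ be equivariant, with $\psi_0-V$ in the Schwartz class and
\[
\e_0:=\|\jb x^2(\psi_0-V)\|_{H^2(\R^2)}\le\e_* .
\]
Then the solution $\psi=(\rho+u)e^{i\theta}$ of \eqref{GP} with data $\psi_0$ satisfies:
\begin{itemize}
\item \emph{(Pointwise decay)} For all $(t,x)\in\R\times\R^2$,
\begin{equation}\label{decay}
|\psi(t,x)-V(x)|\le C\e_0\,(1+|t|+|x|)^{-2/3}.
\end{equation}
\item \emph{(Scattering)} There are solutions $u^\pm$ of \eqref{lin}, with $\sup_t\|u^\pm(t)\|_\cE\le C\e_0$, such that
\begin{equation}\label{scatt}
\|u(t)-u^\pm(t)\|_{\cE}\le C\e_0^2\,\jb t^{-3/5}\qquad\text{for }\pm t\ge0 .
\end{equation}
\item \emph{(Optimality)} If $M=\int_{\R^2}(|\psi_0|^2-|V|^2)\,dx$, then
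\begin{equation}\label{lower}
\liminf_{|t|\to\infty}\,|t|^{2/3}\|\psi(t)-V\|_{L^\infty}\ge c|M|-C\e_0^2 .
\end{equation}
\end{itemize}
\end{thm}

Some comments are in order.

\begin{enumerate}
\item \emph{Comparison with earlier work.} The theorem is the nonlinear counterpart of the decay estimate of \cite{CGP}, with no loss in the rate. We know of no earlier decay rate, and no earlier scattering statement, for nonlinear perturbations of the vortex.

\item \emph{No modulation.} The limit in \eqref{decay} is $V$ itself. No phase shift is created, in spite of the resonance.

\item \emph{The sound front.} The lower bound is attained on the circle $|x|=\sqrt2\,|t|$. Its right-hand side is positive for $u_0=\e\phi$ with $\e$ small, whenever $\int\rho\,\Re\phi\,r\,dr\neq0$.

\item \emph{The assumptions.} The Schwartz condition is only qualitative. Equivariance is used throughout, and we make no claim about perturbations which break it. Apart from classical facts, the proof relies on one external result, the linear Theorem \ref{thmCGP} from \cite{CGP}.
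\end{enumerate}

\section{Ideas of the proof}

\subsection{Singular and regular interactions}
In distorted Fourier space, a quadratic term is an integral of
\[
e^{it\Phi}\,\mathfrak m(k,k_1,k_2)f(t,k_1)f(t,k_2),\qquad \Phi=\om(k)\pm\om(k_1)\pm\om(k_2).
\]
Here $f$ is the profile, and the spectral distribution $\mathfrak m$ is the integral in $r$ of three generalized eigenfunctions. These behave like $r^{-1/2}e^{\pm ikr}$, so $\mathfrak m$ is singular on the planes $k\pm k_1\pm k_2=0$.

By convexity, $\Phi$ does not vanish near these planes, and a normal form is available there. The resonances $\Phi=0$ only meet the regular part of $\mathfrak m$, which comes from bounded values of $r$. This is the dichotomy of \cite{GP}. The new difficulty is that it is not uniform: the gap between the planes and the resonant set closes cubically at zero frequency.

\subsection{The bad frequency}
We split the nonlinearity according to the size $R$ of $t+r$, and consider an output frequency $1/R\le\la\le1$. Inputs of frequency $\nu\ge\la$ carry an energy $\nu^2$. They force the output coherently as long as $\la\nu^2R\lesssim1$, and thereby change the profile by about $(\la R)^{-1/2}$. Only when $\la^3R\gg1$ does the normal form improve on this.

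By finite speed of propagation, this increment of the profile is located at distance $\lesssim R$ from the origin. We therefore use a norm which prescribes exactly such tails. It is just strong enough to give the rate $t^{-2/3}$, so no logarithm may be lost at the scale $\la=R^{-1/3}$.

\subsection{The functional framework}

\subsubsection{Notation}
Functions of $r>0$ are measured in $L^q=L^q(r\,dr)$, and $(F,G)=\int FG\,r\,dr$. A prime denotes $\partial_r$, except on $\om$. For functions of $k>0$ we set
\[
\|g\|^2=\int_0^\infty|g|^2k\,dk,\qquad \check g(x)=\int_0^\infty e^{ikx}g(k)k^{1/2}dk,\quad x\in\R ,
\]
so that $\|\check g\|_{L^2(\R)}=\sqrt{2\pi}\|g\|$.

Fix a smooth $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\varphi(k)=\chi(k)-\chi(2k)$ and $g_\la=\varphi(k/\la)g$. The letters $\la,\mu,\nu$ and $R\ge1$ denote powers of $2$. We write $\la_-=\min(\la,1)$ and $\la_+=\max(\la,1)$, so that $\la=\la_-\la_+$. An exponent $s+$ means $s+\eta$ for an arbitrarily small $\eta>0$. Note that
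\begin{equation}\label{omega}
\om'(k)=\frac{2(k^2+1)}{(k^2+2)^{1/2}}\approx k_+,\qquad \om''(k)=\frac{2k(k^2+3)}{(k^2+2)^{3/2}}\approx k_- .
\end{equation}

\subsubsection{The norm}
For $T\ge0$ let
\begin{equation}\label{X}
\sigma(\la,T)=\la_+^{-6/5}\jb{\la_-T}^{-1/2}\jb{\la_-^3T}^{-1/5},\qquad
\|f\|_X=\sup_{\la}\,\sup_{T\ge0}\frac{\|\check f_\la\|_{L^2(|x|\ge\la_+T)}}{\sigma(\la,T)} .
\end{equation}
With $\ell=\la_-\jb T^{1/3}$ we have
\begin{equation}\label{gamma}
\la\sigma(\la,T)\lesssim\gamma(\la,T):=\la_+^{-1/5}\jb T^{-2/3}\min(\ell^{1/2},\ell^{-1/10}),\qquad \sum_\la\gamma(\la,T)\lesssim\jb T^{-2/3}.
\end{equation}
If $g$ is supported in $k\approx\la$, Plancherel's theorem gives
\begin{equation}\label{tail}
\|\check g\|_{L^2(|x|\ge\la_+T)}\lesssim\min\Big(\|g\|,\ \frac{\|\partial_kg\|+\la^{-1}\|g\|}{\la_+T}\Big).
\end{equation}

\subsection{Structure of the paper}
Section \ref{seclin} contains the linear estimates, and Section \ref{secmu} the analysis of the spectral distribution. The equation for the profile is derived in Section \ref{secdec}. Section \ref{secboot} reduces the bootstrap to a localized estimate, which is proved in Sections \ref{secI} and \ref{secII}. Theorem \ref{main} is deduced in Section \ref{secend}. Since $u(t)\mapsto\bar u(-t)$ preserves \eqref{sys} and \eqref{lin}, it suffices to treat $t\ge0$ in the nonlinear problem.

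\section{The distorted Fourier transform and linear estimates}\label{seclin}

\subsection{Generalized eigenfunctions}
Let $\mathcal S_1$ be the space of $u(r)$ such that $u(r)e^{i\theta}$ is a Schwartz function on $\R^2$. Let $e(k)\in\R^2$ be the unit vector in the direction $(1+k^2+\om(k),-1)$.

\begin{thm}[{\cite[Theorems 1.4 and 1.6]{CGP}}]\label{thmCGP}
For $k>0$ there is a real solution $\Psi=(\Psi_1,\Psi_2)(r,k)$, smooth in $r\ge0$, of
\[
\begin{pmatrix}L+\rho^2&\rho^2\\-\rho^2&-L-\rho^2\end{pmatrix}\Psi=\om(k)\Psi
\]
with the following properties, for all $i,j\ge0$.
\begin{enumerate}
\item[(i)] For $k\le2$,
\begin{align*}
\Psi={}&\Big[\sqrt{\tfrac\pi2}\,c_1(k)\big(J_0(kr)+(\rho-1)\chi(kr)\big)+c_2(k)\frac{\sin(kr-\frac\pi4)}{\sqrt{kr}}(1-\chi(kr))\Big]e(k)\\
&+k\,\mathsf m_0\,\chi(kr)+\mathsf m_1\cos kr+\mathsf m_2\sin kr,
\end{align*}
where $|\partial_k^j(c_1-1)|+|\partial_k^jc_2|\lesssim k^{2-j}\jb{\ln k}^2$ and
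\[
|\partial_r^i\partial_k^j\mathsf m_0|\lesssim\jb r^{j-i-2},\qquad
|\partial_r^i\partial_k^j\mathsf m_{1,2}|\lesssim k^{2-j}\jb{\ln k}^2\jb{kr}^{-3/2}\jb r^{-i}.
\]
\item[(ii)] For $k\ge1/2$,
\[
\Psi=\Big[c_3(k)J_1(kr)\chi(r)+\frac{c_4(k)\cos kr+c_5(k)\sin kr}{\sqrt{kr}}(1-\chi(r))\Big]e(k)+\mathsf m_3\cos kr+\mathsf m_4\sin kr,
\]
where $|\partial_k^jc_{3,4,5}|\lesssim k^{-j}$ and $|\partial_r^i\partial_k^j\mathsf m_{3,4}|\lesssim k^{i-j-1}\jb r^{-1}\jb{kr}^{-1/2-i}$.
\item[(iii)] If $u\in\mathcal S_1$ and $z(k)=(\Psi_1,u)-(\Psi_2,\bar u)$, then $u=\frac1\pi\int_0^\infty(z\Psi_1+\bar z\Psi_2)\,\om'(k)\,dk$.
\end{enumerate}
\end{thm}

Item (iii) is the inversion formula of \cite{CGP} applied to $(u,\bar u)$, with negative frequencies removed by the parity symmetry stated there. Set $a=\Psi_1+\Psi_2$ and $b=\Psi_1-\Psi_2$. Then
\begin{equation}\label{ab}
Lb=\om a,\qquad L_+a=\om b .
\end{equation}
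For a function $f$ of $k$, define
\begin{equation}\label{U}
\cU_tf=\int_0^\infty\big(a\,\Re(e^{-it\om}f)+i\,b\,\Im(e^{-it\om}f)\big)\,k\,dk .
\end{equation}
By \eqref{ab} this solves \eqref{lin}. By (iii), every $v\in\mathcal S_1$ can be written
\begin{equation}\label{inv}
v=\cU_0\Big(\frac{\om'}{\pi k}z\Big),\qquad z=(b,\Re v)+i(a,\Im v).
\end{equation}

\subsection{Wave kernels}
We call \emph{wave kernel} a function
\[
E(r,k)=\sum_\pm e^{\pm ikr}A_\pm(r,k),\qquad |(r\partial_r)^i(k\partial_k)^jA_\pm|\le C_{ij}\jb{kr}^{-1/2}\quad(i,j\ge0),
\]
and we write $Eg=\int_0^\infty E(\cdot,k)g(k)k\,dk$. The letter $E$ may denote a different wave kernel at each occurrence, always with uniform constants $C_{ij}$.

Let $S=\partial_r-\rho'/\rho$. Since $L\rho=0$, we have $L=S^*S$. Also $S(\rho F)=\rho F'$.

\begin{lem}\label{lemE}
Let $E_0$ be $b$ or $\jb ka/k$. Then $E_0$ and $E_0/(r\jb k)$ are wave kernels, and $E_0'$ and $SE_0$ are of the form $kE+\jb r^{-3/2}E$.
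\end{lem}

\begin{proof}
Call symbol a function whose $r\partial_r$ and $k\partial_k$ derivatives of all orders are bounded. Multiplication by a symbol preserves wave kernels. Symbols supported in $kr\lesssim1$ are wave kernels, and so are $J_0(kr)$, $J_1(kr)$ and $J_1'(kr)$. Hence (ii) shows that, for $k\ge1/2$, the components of $\Psi$ and $\Psi'/k$ are wave kernels.

For $k\le2$, the function $(e_1+e_2)/k$ is smooth on $[0,2]$. So it suffices to consider the square bracket in (i), the term $\mathsf m_0\chi(kr)$, and the terms $k^{-1}\mathsf m_{1,2}e^{\pm ikr}$. Each is a wave kernel. When $\partial_r$ falls on a function of $kr$, it produces $kE$. When it falls on $\rho$ or $\mathsf m_0$, it produces $\jb r^{-3}E$. When it falls on $\mathsf m_{1,2}$, we use $k\jb{\ln k}^2\jb{kr}^{-1}\jb r^{-1}\lesssim\jb r^{-3/2}$. This proves the claims on $E_0$ and $E_0'$.

Multiplying \eqref{ab} by $r^2$ and letting $r\to0$ gives $E_0(0,k)=0$. Thus $E_0/r=\int_0^1E_0'(sr,k)\,ds$, and $E_0/(r\jb k)$ is a symbol in the region $r\jb k\le2$. In the region $r\jb k\ge1$, the factor $1/(r\jb k)$ is itself a symbol. Finally $\jb r^2r\rho'/\rho$ is a symbol by \eqref{rho}, which gives the claim on $SE_0$.
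\end{proof}

\subsection{Linear estimates}

\begin{lem}[Free waves]\label{lemG}
Let $g$ be supported in $[\la/4,4\la]$. Then
\begin{equation}\label{transf}
\|r^{1/2-1/q}Eg\|_{L^q}\lesssim\|\check g\|_{L^q(\R)},\qquad 2\le q\le\infty .
\end{equation}
If $\|g\|\le1$, then $G(t)=E(e^{\pm it\om}g)$ satisfies
\begin{gather}
\|G(t)\|_{L^2}\lesssim1,\qquad |G|\lesssim\la\jb{\la r}^{-1/2},\label{G1}\\
\|G(\cdot,r)\|_{L^2_t}\lesssim\min\big(\la_-^{1/2},(\la_+r)^{-1/2}\big),\label{G2}\\
\|r^{1/2}G\|_{L^4_tL^\infty_r}\lesssim\la_-^{-1/4}.\label{G3}
\end{gather}
\end{lem}

\begin{proof}
For $k\in[\la/4,4\la]$, Fourier inversion gives $(kr)^{1/2}A_\pm=\int K_\pm(r,y)e^{iky}dy$ with $|K_\pm|\lesssim\la\jb{\la y}^{-2}$. Hence
\[
r^{1/2}|Eg(r)|\lesssim\sum_\pm\int\la\jb{\la y}^{-2}|\check g(y\pm r)|\,dy .
\]
This gives \eqref{transf} and the first bound in \eqref{G1}. The second bound is Cauchy--Schwarz. For \eqref{G2}, change variables from $k$ to $\om$ and apply Plancherel's theorem in $t$, using $k/\om'\approx\la_-$.

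By \eqref{omega} and van der Corput's lemma, the one dimensional group $e^{\pm it\om(D)}$, localized to $k\approx\la$, maps $L^1(\R)$ to $L^\infty(\R)$ with norm $\lesssim(\la_-|t|)^{-1/2}$. The $TT^*$ argument and \eqref{transf} then give \eqref{G3}.
\end{proof}

On $[\la/4,4\la]$ we have $\la_+/2\le\om'\le9\la_+$. Accordingly, we say that $(t,r)$ is \emph{off the $\la$-cone} if $r\le\la_+|t|/4$ or $r\ge18\la_+|t|$.

\begin{lem}[Decay]\label{lemdecay}
Let $\|f\|_X\le1$, $t\in\R$, and $v_\la=E(e^{-it\om}f_\la)$.
\begin{enumerate}
\item[(i)] Let $B$ be a set of radii $r$ which are off the $\la$-cone and satisfy $|t|+r/\la_+\ge T$. Then
\begin{equation}\label{off}
\|v_\la\|_{L^2(B)}+\la^{-1}\|\jb{\la r}^{1/2}v_\la\|_{L^\infty(B)}\lesssim\sigma(\la,T).
\end{equation}
\item[(ii)] For every $R\ge1$,
\begin{align}
\|v_\la\|_{L^4(r\approx R)}&\lesssim\la_+^{-7/10}(\la_-R)^{-1/2},\label{L4}\\
\|v_\la\|_{L^\infty(r\approx R)}&\lesssim\la_+^{-1/5}(\la_-/R)^{1/2}\jb{\la_-^3R}^{-1/2+}.\label{Linf}
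\end{align}
\item[(iii)] For all $r>0$, $|v_\la(r)|\lesssim\gamma(\la,|t|+r)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If $\la_-T\le1$, this is \eqref{G1}. Otherwise write
\[
f_\la=\frac1{2\pi}\tilde\varphi(k/\la)k^{-1/2}\int e^{-ikx}\check f_\la(x)\,dx,
\]
where $\tilde\varphi$ is smooth, equals $1$ on $[1/2,2]$ and is supported in $[1/4,4]$. The contribution of $|x|\ge\la_+T/10$ is bounded by \eqref{G1} and \eqref{X}.

Let $d=r+\la_+|t|\ge\la_+T$. For $|x|\le\la_+T/10$, the phase $\pm kr-t\om-kx$ has first derivative at least $d/10$ in absolute value, and $j$-th derivative $O(d\la^{1-j})$. We integrate by parts $N$ times in $k$ and use Cauchy--Schwarz in $x$. This bounds the contribution by
\[
\la_+^{-6/5}\,\la\jb{\la r}^{-1/2}(\la d)^{1/2-N}.
\]
Since $\la d\gtrsim\la r+\la_-T$, both norms in \eqref{off} are $O(\la_+^{-6/5}(\la_-T)^{-1})$ for large $N$.

(ii) Let $2\le q<\infty$ and $\vartheta=\frac12-\frac1q$. Apply H\"older's inequality on $|x|\le\la_+/\la_-$ and on the dyadic shells outside. Since $\vartheta<1/2$, we get $\|\check f_\la\|_{L^{q'}(\R)}\lesssim\la_+^{-6/5}(\la_+/\la_-)^\vartheta$. The dispersive estimate and Bernstein's inequality yield, for $q\le\tilde q\le\infty$,
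\[
\|e^{-it\om(D)}\check f_\la\|_{L^{\tilde q}(\R)}\lesssim\la_+^{-6/5}\la^{1/2-1/\tilde q}\jb{\la_-^3t}^{-\vartheta}.
\]
If the shell $r\approx R$ meets the $\la$-cone, then $|t|\approx R/\la_+$, and \eqref{transf} gives
\[
\|v_\la\|_{L^{\tilde q}(r\approx R)}\lesssim\la_+^{-6/5}(\la/R)^{1/2-1/\tilde q}\jb{\la_-^3R/\la_+}^{-\vartheta}.
\]
If it does not, the same bound follows from (i) with $T\approx R/\la_+$. Take $q=\tilde q=4$ to get \eqref{L4}, and $q$ large, $\tilde q=\infty$ to get \eqref{Linf}.

(iii) Use (i) with $T=|t|$ if $r\le|t|/4$, use \eqref{Linf} if $r\ge\max(1,|t|/4)$, and use \eqref{G1} in the remaining bounded region.
\end{proof}

Let now $v=\cU_tf$. From here on, $v_\la$ denotes any finite sum of terms $E(e^{-it\om}f_\la)$ and of their conjugates. By Lemma \ref{lemE},
\begin{equation}\label{pieces}
v=\sum_\la v_\la,\qquad \Re v=\sum_\la\la_-v_\la,\qquad v'=\sum_\la\big(\la v_\la+\jb r^{-3/2}v_\la\big),\qquad \frac vr=\sum_\la\la_+v_\la .
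\end{equation}
Lemma \ref{lemdecay}(iii), \eqref{gamma} and \eqref{G1} give
\begin{gather}
\sum_\la|v_\la|\lesssim(1+|t|+r)^{-2/3}\|f\|_X,\qquad \|v\|_{L^2(r\le R)}\lesssim R^{0+}\|f\|_X,\label{v1}\\
|\Re v|+|v'|+\frac{|v|}r\lesssim\sum_\la\la|v_\la|+\jb r^{-1}(1+|t|+r)^{-2/3}\|f\|_X .\label{v2}
\end{gather}
The second bound in \eqref{v1} uses $\|v_\la\|_{L^2(r\le R)}\lesssim\min(1,\la R)\|f_\la\|$. In \eqref{v2} we used the last identity of \eqref{pieces} for $r\le1$ only. It follows that
\begin{equation}\label{v3}
\|\cU_tf\|_\cE\lesssim\sum_\la\la\|f_\la\|+\jb t^{-2/3+}\|f\|_X\lesssim\|f\|_X .
\end{equation}

\section{The quadratic spectral distribution}\label{secmu}

Given three wave kernels, we localize their spectral distribution to the shell $r\approx R$:
\[
\mathfrak m_R(k,k_1,k_2)=\int\varphi(r/R)E(r,k)E_1(r,k_1)E_2(r,k_2)\,r\,dr,\qquad
\mathfrak d=\min_{\pm,\pm}|k\pm k_1\pm k_2| .
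\]
The first lemma shows that the region $\mathfrak d\ge\delta$ is only felt by the shells with $R\lesssim1/\delta$. The second shows that the resonances lie in such a region.

\begin{lem}\label{lemm}
Let $g,g_1,g_2$ be supported at frequencies $\approx\la,\mu,\nu$, with $\mu\le\nu$. For all $\delta\ge0$,
\[
\iiint_{\mathfrak d\ge\delta}|\mathfrak m_R\,g\,g_1g_2|\,kk_1k_2\,dk\,dk_1dk_2\lesssim R^{-1/2}\min(\la,\mu)^{1/2}\jb{R\delta}^{-4}\|g\|\|g_1\|\|g_2\| .
\]
\end{lem}

\begin{proof}
The integrand of $\mathfrak m_R$ is a sum of exponentials $e^{ir(\pm k\pm k_1\pm k_2)}$ times amplitudes supported in $r\approx R$. The $j$-th derivative of each amplitude is $O(R^{-1/2-j}(kk_1k_2)^{-1/2})$. Integration by parts gives
\[
|\mathfrak m_R|\lesssim R^{1/2}(kk_1k_2)^{-1/2}\jb{R\mathfrak d}^{-6}.
\]
Now apply Young's inequality, with $\jb{R\,\cdot}^{-2}$ and the function of lowest frequency in $L^1$, and the other two in $L^2$.
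\end{proof}

\begin{lem}[Lower bound for the phases]\label{lemphase}
There is $c_0>0$ with the following property. Let $\xi_1\le\xi_2\le\xi_3$ be the numbers $k,k_1,k_2$ in increasing order. If $\mathfrak d\le c_0\xi_1(\xi_3)_-^2$, then for all signs
\[
|\om(k)\pm\om(k_1)\pm\om(k_2)|\ge c_0\,\xi_1\xi_3(\xi_3)_- .
\]
\end{lem}

\begin{proof}
As $\mathfrak d<\xi_1$, we must have $\mathfrak d=|\xi_3-\xi_2-\xi_1|$, and so $\xi_3\le3\xi_2$. By \eqref{omega},
\[
\om(\xi_1+\xi_2)-\om(\xi_1)-\om(\xi_2)=\int_0^{\xi_1}\!\!\int_0^{\xi_2}\om''(x+y)\,dy\,dx\gtrsim\xi_1\xi_3(\xi_3)_- ,
\]
while $|\om(\xi_3)-\om(\xi_1+\xi_2)|\lesssim(\xi_3)_+\mathfrak d\le c_0\xi_1\xi_3(\xi_3)_-$. For small $c_0$ this bounds $\om(\xi_3)-\om(\xi_2)-\om(\xi_1)$ from below. The other choices of signs are larger in absolute value.
\end{proof}

\section{The main nonlinear decomposition}\label{secdec}

By \cite{BS}, the solution is global and $\psi-V\in C(\R;H^1)$. It is equivariant by uniqueness, and locally bounded in time with values in $L^\infty$ because $|u|^2\le2\|u'\|_{L^2}\|u/r\|_{L^2}$. Standard weighted energy estimates then give $u\in C^\infty(\R;\mathcal S_1)$. This justifies the computations below.

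\subsection{The renormalized profile}
The terms $n\beta$ and $\rho|u|^2$ in \eqref{sys} contain $\beta$ without a derivative, and are too large at low frequencies. Adapting \cite{GNT2,GNT3}, we set
\begin{equation}\label{def}
\begin{gathered}
w=L_+^{-1}(\rho|u|^2),\qquad h=\alpha+w,\qquad v=h+i\beta,\\
z=(b,h)+i(a,\beta),\qquad f=e^{it\om}\frac{\om'}{\pi k}z .
\end{gathered}
\end{equation}

To estimate $w$, let $y_0$ and $y_\infty$ be solutions of $L_+y=0$ with $y_0\sim r$ at $0$ and $y_\infty\sim r^{-1/2}e^{-\sqrt2r}$ at infinity. They are independent, since $L_+=S^*S+2\rho^2$ has no kernel in $L^2$. By \eqref{rho}, $y_\infty=O(1/r)$ at $0$ and $y_0=O(r^{-1/2}e^{\sqrt2r})$ at infinity, with the corresponding bounds for their derivatives. Up to a constant factor,
\[
w=y_\infty\int_0^ry_0\,\rho|u|^2s\,ds+y_0\int_r^\infty y_\infty\,\rho|u|^2s\,ds .
\]
Consequently
\begin{equation}\label{w}
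|w|+|w'|+|w|/r\lesssim e^{-|\cdot|}*|u|^2,\qquad\text{where}\quad K*F(r):=\int_0^\infty K(r-s)F(s)\,ds .
\end{equation}
By elliptic regularity $w\in\mathcal S_1$. Hence \eqref{inv} applies, and $v(t)=\cU_tf(t)$.

\subsection{The equation for the profile}
We will compare all nonlinear terms with
\[
m=|v|^2+e^{-|\cdot|/2}*|v|^2,\qquad p=|h|+|v'|+|v|/r+m .
\]

\begin{prop}\label{propeq}
Assume that $\|u(t)\|_{L^\infty}$ is small. Then
\begin{equation}\label{wm}
|u|^2+|w|+|w'|+|w|/r\lesssim m ,
\end{equation}
and $\partial_tf$ is a finite sum of terms
\begin{equation}\label{eq}
e^{it\om}\jb k^{-1}(E,\cQ),\qquad e^{it\om}\jb k^{-1}(E,\cC),\qquad e^{it\om}\jb k^{-1}k^{-1}(E,\cD),
\end{equation}
where
\begin{equation}\label{QCD}
\cQ\in\{h^2,\ hh',\ h\beta'\},\qquad |\cC|\lesssim mp,\qquad |\cD|\lesssim\jb r^{-3/2}m^{1/2}p .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{w}, $|u|^2\le2|v|^2+C\|u\|_{L^\infty}^2e^{-|\cdot|}*|u|^2$. Convolve with $e^{-|\cdot|/2}$ and absorb the last term. This gives $e^{-|\cdot|/2}*|u|^2\lesssim m$, and \eqref{wm} follows.

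From \eqref{sys} we have $\partial_t|u|^2=2(\alpha L\beta-\beta L\alpha)-2\rho n\beta$. Therefore
\[
\partial_t\beta=-L_+h-n\alpha,\qquad
L_+(\partial_th-L\beta)=L(2\rho\alpha\beta)+2\rho(\alpha L\beta-\beta L\alpha)+L(|u|^2\beta).
\]
Integration by parts gives
\begin{align*}
(a,L(2\rho\alpha\beta))&=2(\rho a'-\rho'a,\ \alpha\beta'+\beta\alpha'),\\
(a,2\rho(\alpha L\beta-\beta L\alpha))&=2(\rho a'+\rho'a,\ \alpha\beta'-\beta\alpha').
\end{align*}
In the sum, $\beta\alpha'$ survives only with the decaying coefficient $\rho'$. Using \eqref{ab}, we obtain
\begin{equation}\label{z}
(\partial_t+i\om)z=\frac1\om\Big[4(a',\rho\alpha\beta')-4(a,\rho'\beta\alpha')+\big(Sa,S(|u|^2\beta)\big)\Big]-i(a,n\alpha).
\end{equation}

Multiply \eqref{z} by $\om'/(\pi k)\approx\jb k/k$, and note that $\om\approx k\jb k$. By Lemma \ref{lemE}, $a'/\om$ and $Sa/\om$ become kernels of the form
\[
\jb k^{-1}E+\jb k^{-1}k^{-1}\jb r^{-3/2}E,
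\]
and $a/\om$ becomes $\jb k^{-1}k^{-1}E$. The square bracket thus contributes
\[
\cQ=h\beta',\qquad \cC\in\{w\beta',\ S(|u|^2\beta)\},\qquad
\cD\in\{\rho'\beta\alpha',\ \jb r^{-3/2}\alpha\beta',\ \jb r^{-3/2}S(|u|^2\beta)\}.
\]
For the last term of \eqref{z}, write
\[
(a,n\alpha)=\chi(k)(a,n\alpha)+(1-\chi(k))\,\om^{-1}(Sb,S(n\alpha)),\qquad
n\alpha=2\rho h^2+\cC_0,
\]
where $\cC_0=|u|^2\alpha-2\rho w(h+\alpha)$. For $k\ge1$ we have $Sb=kE$. So this term contributes $\cQ\in\{h^2,hh'\}$ and $\cC\in\{\cC_0,S\cC_0\}$. The bounds \eqref{QCD} follow from \eqref{wm}, since $|u|\lesssim m^{1/2}\lesssim1$ and $|\alpha|+|u'|+|u|/r\lesssim p$.
\end{proof}

\section{Bootstrap and basic a priori bounds}\label{secboot}

\subsection{Bootstrap strategy}
By \eqref{ab}, $z=\om^{-1}(a,L_+h)+i(a,\beta)$ and $(a,\beta)=\om^{-1}(b,L\beta)$. Let $Z=\om'z/(\pi k)$. For $\la\le1$ use the first identity and $|E|+|k\partial_kE|\lesssim\jb{kr}^{1/2}$. For $\la>1$ use both identities and the dual of the $L^2$ bound in \eqref{G1}. This gives
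\[
\|Z_\la\|+\la_-\|\partial_kZ_\la\|\lesssim\la_+^{-2}\big\|\jb r^2(|L_+h|+|L\beta|+|\beta|)\big\|_{L^2}.
\]
Since $L_+h=L_+\alpha+\rho|u|^2$, \eqref{tail} implies $\|f(0)\|_X\lesssim\e_0$. The same estimate, applied to differences and combined with $|e^{it\om}-e^{it'\om}|\lesssim(|t-t'|\om)^{1/4}$, shows that $t\mapsto f(t)$ is continuous in $X$.

Until the end of Section \ref{secII} we assume that, for a small $\e_1>0$,
\begin{equation}\label{boot}
\|f(t)\|_X+\|u(t)\|_{L^\infty}\le\e_1\qquad\text{for }0\le t\le T_* .
\end{equation}

\begin{prop}\label{propboot}
For $0\le t\le t'\le T_*$ and all $\la$,
\[
\|f(t')-f(t)\|_X\lesssim\e_1^2,\qquad \|f_\la(t')-f_\la(t)\|\lesssim\e_1^2\sigma(\la,t).
\]
\end{prop}

We reduce this to a localized estimate. Let $\zi_1=\mathbf 1_{[0,8)}(t)\chi(r)$ and $\ze_1=0$. For $R\ge2$ let
\[
\zi_R=\mathbf 1_{[4R,8R)}(t)\,\chi(2r/R),\qquad \ze_R=\mathbf 1_{[0,8R)}(t)\,\varphi(r/R).
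\]
The functions $\zeta_R=\zi_R+\ze_R$ sum to $1$ on $\{t\ge0\}$, by telescoping. For $R\ge2$, the support of $\zi_R$ lies in $r\le t/4$, which is off every $\la$-cone.

\begin{prop}\label{proploc}
Let $I\subset[0,T_*]$ be an interval. Let $G=E(e^{it\om}g)$, with $g$ supported in $[\la/2,2\la]$ and $\|g\|\le1$. If $F$ is one of $\cQ$, $\cC$, $\la^{-1}\cD$, then
\begin{equation}\label{loc}
\Big|\int_I(\zeta_RF,G)\,dt\Big|\lesssim\e_1^2\la_+\,\tilde\sigma(\la,R),\qquad
\tilde\sigma(\la,R):=\begin{cases}\sigma(\la,R)&\text{if }\la R\ge1,\\ \la R+R^{-1/4}&\text{if }\la R<1.\end{cases}
\end{equation}
\end{prop}

\begin{proof}[Proof of Proposition \ref{propboot} assuming Proposition \ref{proploc}]
Insert $\zeta_R$ in \eqref{eq} and integrate over $[t,t']$. This gives $f(t')-f(t)=\sum_{R>t/8}f^R$. By duality, $\|f^R_\la\|\lesssim\e_1^2\tilde\sigma(\la,R)$.

At time $s$ we have $\partial_k(e^{is\om}E)=e^{is\om}(s\om'E+rE+k^{-1}E)$. On the support of $\zeta_R$, the factor $r/R$ can be absorbed in the wave kernel, and $s=\int_0^{8R}\mathbf 1_{s>s'}\,ds'$. Since $I$ is arbitrary in \eqref{loc}, it follows that
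\[
\|\partial_kf_\la^R\|\lesssim\e_1^2(\la_+R+\la^{-1})\,\tilde\sigma(\la,R).
\]

For $R\ge1/\la_-$, the weight $\sigma(\la,R)$ decays in $R$ with an exponent between $1/2$ and $7/10$. Moreover $\sum_{R<1/\la}\tilde\sigma(\la,R)\lesssim1$. Hence $\sum_{R>t/8}\tilde\sigma(\la,R)\lesssim\sigma(\la,t)$. This proves the second claim, and handles $T\le1/\la_-$ in the definition of the $X$ norm. For $T\ge1/\la_-$, \eqref{tail} bounds the tail of $f_\la(t')-f_\la(t)$ by $C\e_1^2$ times
\[
\sum_{R<1/\la}\frac{\tilde\sigma(\la,R)}{\la T}+\sum_{1/\la_-\le R\le T}\frac RT\sigma(\la,R)+\sum_{R>T}\sigma(\la,R)\lesssim\sigma(\la,T).\qedhere
\]
\end{proof}

\subsection{Preliminary bounds}

\begin{lem}\label{lemap}
Let $t\in[0,T_*]$. In \emph{(a)--(c)}, the norms are taken over the support of the indicated cutoff at time $t$.
\begin{enumerate}
\item[(a)] For $\zi_R$: $\ \|\jb r^{1/2}(|\cQ|+|\cC|)\|_{L^2}\lesssim\e_1^2R^{-4/3+}$.
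\item[(b)] For $\ze_R$: $\ \|\cC\|_{L^1}\lesssim\e_1^2R^{-1+}$ and $\|\cC\|_{L^2}\lesssim\e_1^2R^{-5/3+}$.
\item[(c)] For $\zeta_R$: $\ \|\jb r^{7/6}\cD\|_{L^2}\lesssim\e_1^2R^{-4/3+}$ and $\|\cQ\|_{L^1}+\|\cC\|_{L^1}\lesssim\e_1^2$.
\item[(d)] For all $\la$: $\ \|\partial_tf_\la(t)\|\lesssim\e_1^2\la_+^{-1}\jb t^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{v1},
\begin{equation}\label{m}
m\lesssim\e_1^2(1+t+r)^{-4/3},\qquad \|m\|_{L^1(r\le R)}\lesssim\e_1^2R^{0+},\qquad \|m\|_{L^2}\lesssim\e_1^2\jb t^{-2/3+}.
\end{equation}
The third bound follows from the first two by summing over dyadic shells. With \eqref{v3} we get $\|p\|_{L^2}\lesssim\e_1$. This gives the second bound in (c), and all of (a)--(c) for $R=1$. Let $R\ge2$.

\emph{The support of $\zi_R$.} Apply \eqref{off} with $T=t\approx R$, together with \eqref{gamma}, \eqref{pieces}, \eqref{v2} and \eqref{m}. We get
\[
\|p\|_{L^2}\lesssim\e_1R^{-2/3+},\qquad \jb r^{1/2}(|h|+m)+m^{1/2}\lesssim\e_1R^{-2/3}.
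\]
This gives (a), and the bound on $\cD$ in this region.

\emph{The support of $\ze_R$.} We claim that
\begin{equation}\label{mp}
\|m^{1/2}p\|_{L^2(R/2\le r\le2R)}\lesssim\e_1^2R^{-1+}.
\end{equation}
By \eqref{m} and \eqref{QCD}, this implies (b) and the rest of (c).

Suppose first that $t\le R/100$, and let $r\ge R/4$. For $\la\le1$ the point $(t,r)$ is off the $\la$-cone, so $|v_\la|\lesssim\e_1\la\jb{\la r}^{-1}$ by \eqref{off}. For $\la\ge1$ we use \eqref{Linf}. Summing, $|v|\lesssim\e_1R^{-1+}$. Hence $m^{1/2}\lesssim\e_1R^{-1+}$ for $r\ge R/2$, and \eqref{mp} follows from $\|p\|_{L^2}\lesssim\e_1$.

Suppose now that $t\ge R/100$. For any $t>0$, the frequencies $\la\ge8R/t$ are off their cone when $r\le2R$, so that
\begin{equation}\label{high}
\sum_{\la\ge8R/t}\la\|v_\la\|_{L^2(r\le2R)}\lesssim\e_1\jb t^{-2/3}.
\end{equation}
We multiply this part of \eqref{v2} by $m^{1/2}\lesssim\e_1R^{-2/3}$. The remaining frequencies are bounded by $800$. By \eqref{Linf} and \eqref{m}, the rest of $p$ is therefore $O(\e_1R^{-1+})$ pointwise, and we multiply it by $\|m^{1/2}\|_{L^2}\lesssim\e_1R^{0+}$. This proves \eqref{mp}.

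\emph{Proof of} (d). By the duals of the two bounds in \eqref{G1},
\[
\la_+\|\partial_tf_\la\|\lesssim\sum\big(\|\cQ\|_{L^2}+\|\cC\|_{L^2}+\|\cD\|_{L^1}+\|\cD\|_{L^2}\big),
\]
where the sum runs over the terms in \eqref{eq}. Only the cutoffs with $R>t/8$ are nonzero at time $t$. By (a)--(c), every contribution is $O(\e_1^2\jb t^{-4/3+})$, except that of $\ze_R\cQ$. We also have $\|\cQ\|_{L^2}\le\|h\|_{L^\infty}\|p\|_{L^2}\lesssim\e_1^2$, so we may assume $t\ge8$.

On $r\approx R$, \eqref{L4} gives
\[
\|h\|_{L^4}\lesssim\e_1R^{-1/2},\qquad \sum_{\la<8R/t}\la\|v_\la\|_{L^4}\lesssim\e_1(R/t)^{3/10}R^{-1/2}.
\]
With \eqref{v2} and \eqref{high}, we find
\[
\|\ze_R\cQ\|_{L^2}\lesssim\e_1^2\big((R/t)^{3/10}R^{-1}+R^{-2/3}t^{-2/3}+R^{-5/3}\big).
\]
The sum over $R>t/8$ is $O(\e_1^2/t)$.
\end{proof}

\section{Weighted estimates part I: the main quadratic interaction}\label{secI}

Here we prove \eqref{loc} for $\ze_R\cQ$ when $\la R\ge1$. We drop the factor $\e_1^2$ and set $Y=\la_-^3R$. The goal is the bound
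\begin{equation}\label{goal}
\la_+\sigma(\la,R)\approx\la_+^{-1/5}(\la_-R)^{-1/2}\jb Y^{-1/5}\gtrsim\la_+^{-1/5}\la_-^{-1/2}R^{-7/10}.
\end{equation}

\subsection{Setup and reductions}
Expand both factors of $\cQ$ by \eqref{pieces}. The part of $v'$ with the factor $\jb r^{-3/2}$ produces a term of size $|h|R^{-13/6}$. It obeys the bounds of Lemma \ref{lemap}(b), and is treated with $\cC$ in Section \ref{secII}.

For $\mu\le\nu$ we have $\mu\nu_-\le\mu_-\nu$. So, whichever factor is differentiated, it suffices to bound $\sum_{\mu\le\nu}|\mathcal T_{\mu\nu}|$, where $I\subset[0,8R]$ and
\begin{align*}
\mathcal T_{\mu\nu}&=\mu_-\nu\int_I\big(\varphi(r/R)\,v_\mu v_\nu,\,G\big)\,dt\\
&=\mu_-\nu\int\mathbf 1_I(t)\iiint e^{it\Phi}\,\mathfrak m_R\ g(k)f_\mu(t,k_1)f_\nu(t,k_2)\,kk_1k_2\,dk\,dk_1dk_2\,dt .
\end{align*}
Here $\Phi=\om(k)\pm\om(k_1)\pm\om(k_2)$. Complex conjugations of the inputs play no role and are omitted.

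Let $\kappa=\min(\la,\mu)$. By Lemma \ref{lemm}, the part of the integral where $\mathfrak d\ge\delta$ is bounded by
\begin{equation}\label{reg}
R^{1/2}\kappa^{1/2}\mu_-\nu_-\,\nu_+^{-1/5}\jb{R\delta}^{-4}.
\end{equation}

\smallskip\noindent\emph{Unbalanced frequencies.}
Suppose that the largest of $\la,\mu,\nu$ is at least $16$ times the second largest. Then $\mathfrak d\gtrsim\max(\la,\nu)$, and \eqref{reg} gives
\[
|\mathcal T_{\mu\nu}|\lesssim R^{-2}(\mu R)^{3/2}(\nu R)\big(R\max(\la,\nu)\big)^{-4}.
\]
The sum is $O(R^{-2}(\la R)^{-1})$, which is acceptable by \eqref{goal}. Two cases remain:
\[
\text{(LH)}\quad \nu\approx\la,\ \ \kappa\approx\mu;\qquad\qquad
\text{(HH)}\quad \mu\approx\nu>8\la,\ \ \kappa=\la .
\]

\smallskip\noindent\emph{Early times.}
Let $t_*=R/(40\nu_+)$. For $t\le t_*$, the shell $R/2\le r\le2R$ is off the $\mu$-cone and off the $\nu$-cone. We have
\[
\mu_-\sigma\big(\mu,R/(2\mu_+)\big)\lesssim\mu_+^{7/10}\mu_-\sigma(\mu,R)\lesssim\mu_+^{-1/2}R^{-2/3},
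\]
and the same for $\nu$. Hence, by \eqref{off}, on this shell
\[
\mu_-\|v_\mu\|_{L^\infty}\lesssim\mu_-^{1/2}R^{-7/6},\qquad \nu\|v_\nu\|_{L^2}\lesssim\nu_+^{1/2}R^{-2/3}.
\]
These times contribute $O(R^{-5/6}\mu_-^{1/2}\nu_+^{-1/2})$. The sum over $\mu\le\nu$ and $\nu\gtrsim\la$ is $O(\la_+^{-1/5}R^{-5/6})$, which is acceptable. From now on we assume $I\subset[t_*,8R]$.

\smallskip\noindent\emph{The splitting.}
By Lemma \ref{lemphase} there is a constant $c'>0$ such that, on the support of the integral,
\begin{equation}\label{gap}
|\Phi|\le\Omega:=c'\kappa\nu\nu_-\quad\Longrightarrow\quad \mathfrak d\ge\delta:=c'\kappa\nu_-^2 .
\end{equation}
Let $y=\kappa\nu_-^2R$. If $y\le1$, we bound the whole of $\mathcal T_{\mu\nu}$ by \eqref{reg} with $\delta=0$.

If $y>1$, extend $f|_I$ to $t\in\R$ continuously, by constants. Let $\phi$ be a Schwartz function of integral one whose Fourier transform is supported in $[-\frac13,\frac13]$. For a function $F$ of time, let $F^\flat$ be its convolution with $\Omega\phi(\Omega\,\cdot)$, and let $F^\sharp=F-F^\flat$. Decompose
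\begin{equation}\label{split}
\mathbf 1_If_\mu f_\nu=\mathbf 1_I^\flat f_\mu^\flat f_\nu^\flat+\mathbf 1_I^\sharp f_\mu^\flat f_\nu^\flat+\mathbf 1_I\big(f_\mu^\sharp f_\nu+f_\mu^\flat f_\nu^\sharp\big).
\end{equation}
The profile $f^\flat(t)$ is an average of values of $f$. So it is bounded in $X$, and Lemma \ref{lemdecay} applies to it at all times.

The first term in \eqref{split} has time frequencies in $[-\Omega,\Omega]$. By \eqref{gap} it only involves the regular part $\mathfrak d\ge\delta$ of the distribution. The other two terms are the boundary term and the cubic term of a normal form on the singular part.

\subsection{The regular part}
Since $\|\mathbf 1_I^\flat\|_{L^1}\lesssim R$, the first term in \eqref{split} obeys \eqref{reg}. So both this term and the case $y\le1$ are bounded by
\[
R^{1/2}\kappa^{1/2}\mu_-\nu_-\nu_+^{-1/5}\jb y^{-4}.
\]

In case (LH) we have $\mu\approx y/(\la_-^2R)$, and the bound is
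\[
\lesssim\la_+^{-1/5}(\la_-R)^{-1/2}\,Y^{-1/2}\,y^{3/2}\jb y^{-4}.
\]
As $\mu$ varies, $y$ runs over powers of two, and $y\lesssim Y$ if $Y<1$. The sum over $\mu$ is therefore $O(\la_+^{-1/5}(\la_-R)^{-1/2}\jb Y^{-1/2})$.

In case (HH) we have $y=\la\nu_-^2R\ge Y$, and the bound is
\[
\lesssim(\la R)^{-1/2}\,\nu_+^{-1/5}\,y\jb y^{-4}.
\]
We sum in $y$ for $\nu\le1$, and use the factor $\nu_+^{-1/5}$ for $\nu>1$. The result is $O((\la R)^{-1/2}\jb Y^{-1})$. Both sums are bounded by \eqref{goal}.

\subsection{The singular part}
Let $y>1$. We have $\|\mathbf 1_I^\sharp\|_{L^1}\lesssim\Omega^{-1}$ and $\|F^\sharp\|_{L^q_t}\lesssim\Omega^{-1}\|\partial_tF\|_{L^q_t}$. Since $I\subset[t_*,8R]$, Lemma \ref{lemap}(d) gives
\begin{equation}\label{sharp}
\big\|\,\|f^\sharp_{\la'}(t)\|\,\big\|_{L^q_t}\lesssim\Omega^{-1}(\la'_+)^{-1}\nu_+^{1/4}R^{1/q-1},\qquad \la'\in\{\mu,\nu\},\quad q\in\{1,\tfrac43\}.
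\end{equation}
All spatial norms below are taken over $r\approx R$.

\smallskip\noindent\emph{Case} (LH).
Here $\mu_-\nu/\Omega\approx(\mu_+\la_-)^{-1}$, and $y>1$ implies $Y\gtrsim1$. For the boundary term, put $v_\mu$ and $G$ in $L^2$, and apply \eqref{Linf} to $v_\nu$. This gives
\[
\mu_+^{-1}\la_+^{-1/5}(\la_-R)^{-1/2}Y^{-1/2+}.
\]
For the cubic term, put the $\sharp$ input in $L^{4/3}_tL^2$, the other input in $L^\infty_tL^2$, and $G$ in $L^4_tL^\infty$. By \eqref{sharp} and \eqref{G3} we get
\[
(\mu_+\la_-)^{-1}\cdot\la_+^{-3/4}R^{-1/4}\cdot R^{-1/2}\la_-^{-1/4}=\mu_+^{-1}\la_+^{-3/4}(\la_-R)^{-1/2}Y^{-1/4}.
\]
The sum of $\mu_+^{-1}$ over $(\la_-^2R)^{-1}\lesssim\mu\lesssim\la$ is $O(\log(2+Y))$. Since $1/4>1/5$, both contributions are bounded by \eqref{goal}.

\smallskip\noindent\emph{Case} (HH).
Here $\mu_-\nu/\Omega\approx\la^{-1}$. For the boundary term, put $G$ in $L^2$ and apply \eqref{L4} to both inputs. This gives
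\[
\la^{-1}\nu_+^{-7/5}(\nu_-R)^{-1}=\nu_+^{-7/5}(\la R)^{-1/2}y^{-1/2}.
\]
For the cubic term, put the $\sharp$ input in $L^1_tL^2$, and the other input and $G$ in $L^\infty_tL^4$. By \eqref{G1}, $\|G(t)\|_{L^4}\lesssim(\la/R)^{1/4}$. We get
\[
\la^{-1}\cdot\nu_+^{-3/4}\cdot\nu_+^{-7/10}(\nu_-R)^{-1/2}\cdot(\la/R)^{1/4}\le\nu_+^{-1}(\la R)^{-1/2}y^{-1/4}.
\]
Since $y\ge\max(1,Y)$, the sum over $\nu$ is $O((\la R)^{-1/2}\jb Y^{-1/4})$, which is again bounded by \eqref{goal}.

\section{Weighted estimates part II: lower order terms}\label{secII}

We complete the proof of Proposition \ref{proploc}, again dropping $\e_1^2$. Since $\jb r^{-7/6}\in L^2$, Lemma \ref{lemap}(c) and Cauchy--Schwarz give
\begin{equation}\label{D}
\int\|\mathbf 1_I\zeta_R\cD\|_{L^2_t}\,r\,dr\lesssim R^{-5/6+},\qquad \int_I\|\zeta_R\cD\|_{L^1}dt\lesssim R^{-1/3+}.
\end{equation}

\subsection{Very low frequencies}
If $\la R<1$, use $|G|\lesssim\la$. By Lemma \ref{lemap}(c), the terms $\cQ$ and $\cC$ contribute $O(\la R)$. By \eqref{D}, the term $\la^{-1}\cD$ contributes $O(R^{-1/3+})$. This is \eqref{loc}.

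From now on $\la R\ge1$, and it suffices to reach the last expression in \eqref{goal}.

\subsection{Localized terms}
By \eqref{G2} and \eqref{D}, the term $\la^{-1}\cD$ contributes
\[
\la^{-1}\la_-^{1/2}R^{-5/6+}=\la_+^{-1}\la_-^{-1/2}R^{-5/6+}.
\]

\subsection{The interior region}
Let $F$ be $\cQ$ or $\cC$. By \eqref{G2}, Cauchy--Schwarz in $r$ and Lemma \ref{lemap}(a),
\[
\Big|\int_I(\zi_RF,G)\,dt\Big|\lesssim\la_+^{-1/2}\Big(\int_0^{2R}\frac{dr}{\jb r}\Big)^{1/2}\|\jb r^{1/2}\zi_RF\|_{L^2(I;L^2)}\lesssim\la_+^{-1/2}R^{-5/6+}.
\]

\subsection{Cubic terms in the exterior region}
We estimate $\int_I(\ze_R\cC,G)\,dt$ in two ways, using Lemma \ref{lemap}(b). By \eqref{G3}, it is bounded by
\[
\la_-^{-1/4}R^{-1/2}\|\ze_R\cC\|_{L^{4/3}(I;L^1)}\lesssim\la_-^{-1/4}R^{-3/4+}.
\]
By \eqref{G2}, it is also bounded by
\[
(R/\la_+)^{1/2}\|\ze_R\cC\|_{L^2(I;L^2)}\lesssim\la_+^{-1/2}R^{-2/3+}.
\]
The geometric mean is $\la_+^{-1/4}\la_-^{-1/8}R^{-17/24+}$, and $17/24>7/10$. This proves Proposition \ref{proploc}, and with it Proposition \ref{propboot}.

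\section{Pointwise estimates and asymptotic behavior}\label{secend}

\subsection{Decay}
Under \eqref{boot}, Proposition \ref{propboot} gives $\|f(t)\|_X\le C(\e_0+\e_1^2)$. Since $u=v-w$, the bounds \eqref{v1}, \eqref{wm} and \eqref{m} give
\[
|u(t,r)|\le C(\e_0+\e_1^2)(1+t+r)^{-2/3}.
\]
Take $\e_1$ to be a large fixed multiple of $\e_0$. For small $\e_0$, a continuity argument shows that \eqref{boot} holds for every $T_*$. This proves \eqref{decay}.

\subsection{Scattering}
By Proposition \ref{propboot}, each $f_\la(t)$ converges as $t\to\infty$, and the limiting profile $f^\infty$ satisfies
\[
\|f(t)-f^\infty\|_X\lesssim\e_0^2,\qquad \|f_\la(t)-f^\infty_\la\|\lesssim\e_0^2\sigma(\la,t).
\]
Let $u^+(t)=\cU_tf^\infty$. This solves \eqref{lin}, and $\|u^+(t)\|_\cE\lesssim\e_0$ by \eqref{v3}. We have $u-u^+=\cU_t(f(t)-f^\infty)-w$. By \eqref{v3}, \eqref{gamma}, \eqref{wm} and \eqref{m},
\[
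\|u(t)-u^+(t)\|_\cE\lesssim\e_0^2\sum_\la\la\sigma(\la,t)+\e_0^2\jb t^{-2/3+}+\|m\|_{L^2}\lesssim\e_0^2\jb t^{-2/3+}.
\]
This proves \eqref{scatt}.

\subsection{Optimality}
We evaluate $\beta=\Im u=\Im v$ at $r=\sqrt2\,t$. By Proposition \ref{propboot} and \eqref{v1},
\begin{equation}\label{front}
\beta(t,r)=\frac1\pi\Im\int_0^\infty b(r,k)\,e^{-it\om}z(0,k)\,\om'(k)\,dk+O(\e_0^2t^{-2/3}).
\end{equation}
Let $A\ge1$. By Lemma \ref{lemdecay}(iii), the dyadic frequencies with $\la t^{1/3}\notin[1/A,A]$ contribute $O(\e_0A^{-1/10}t^{-2/3})$ when $t\ge A^3$.

In the remaining range set $k=\ell t^{-1/3}$. By Theorem \ref{thmCGP}(i), $a\to0$ and $b\to\sqrt\pi\rho$ pointwise and boundedly as $k\to0$. Hence $z(0,k)\to\sqrt\pi\,(\rho,h(0))$. Moreover, as $t\to\infty$, uniformly for $\ell$ in compact subsets of $(0,\infty)$,
\[
b(r,k)=\sqrt2\,(kr)^{-1/2}\big(\cos(kr-\tfrac\pi4)+o(1)\big),\qquad kr-t\om(k)=-\ell^3/\sqrt8+o(1).
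\]
The part of the cosine containing $e^{-ikr}$ does not contribute in the limit, by the Riemann--Lebesgue lemma. Let $t\to\infty$ and then $A\to\infty$. We find that $t^{2/3}$ times the main term in \eqref{front} converges to a positive constant times
\[
(\rho,h(0))\ \Im\Big(e^{-i\pi/4}\int_0^\infty\ell^{-1/2}e^{-i\ell^3/\sqrt8}\,d\ell\Big)
=-\tfrac13\,8^{1/12}\,\Gamma(\tfrac16)\sin(\tfrac\pi3)\,(\rho,h(0)).
\]
Finally, $(\rho,h(0))=M/(4\pi)+O(\e_0^2)$ by \eqref{w}. This gives \eqref{lower} and completes the proof of Theorem \ref{main}. \qed

\end{document}
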